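# On the blow up of overpopulated solutions of the relativistic Nordheim equation for massless bosons.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the relativistic Boltzmann equation for massless bosons, with elastic collisions and a scattering amplitude bounded from below. We prove that a spatially periodic solution cannot be global if it contains more particles than the Planck distribution with the same energy and momentum. Neither isotropy nor spatial homogeneity is assumed, and the threshold is optimal. For the constant amplitude of the $\phi^4$ theory we construct local bounded solutions and show that all the overpopulated ones blow up in finite time. We also obtain a blow-up condition that involves the data only in a ball.

## 1. Introduction.

This paper deals with a gas of massless bosons that interact through elastic binary collisions. The occupation number $f(t,x,p)\ge0$, with $x,p\in\mathbb R^3$, solves

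$$\partial_tf+\hat p\cdot\nabla_xf=\frac1{|p|}\int_{\mathbb R^3}\int_{S^2}W\,q(f)\,d\sigma\,\frac{dp_*}{|p_*|},\qquad \hat p=\frac p{|p|},\tag{1.1}$$

$$q(f)=f'f'_*(1+f)(1+f_*)-ff_*(1+f')(1+f'_*).$$

Here $f_*,f',f'_*$ are the values of $f$ at $p_*,p',p'_*$. The outgoing momenta are determined by $p'+p'_*=p+p_*$, by $|p'|+|p'_*|=|p|+|p_*|$, and by the direction $\sigma$ of $p'$ in the centre of momentum frame. The measure $d\sigma$ is the uniform probability on $S^2$. Up to a numerical factor, $W$ is the squared scattering amplitude, and we assume

$$W\ge W_0>0.\tag{1.2}$$

In the massless $\phi^4$ theory $W$ is constant. The tree-level amplitude for the scattering of two gluons also satisfies (1.2).

The densities of particles, energy, momentum and entropy are

$$N=\int f\,dp,\qquad E=\int|p|f\,dp,\qquad P=\int pf\,dp,\qquad S=\int s(f)\,dp,$$

where $s(f)=(1+f)\log(1+f)-f\log f$. The regular equilibria are the Bose–Einstein distributions

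$$M_{\alpha,\beta}(p)=\frac1{e^{\alpha+\beta_0|p|-\beta'\cdot p}-1},\qquad \alpha\ge0,\quad \beta=(\beta_0,\beta'),\quad\beta_0>|\beta'|.\tag{1.3}$$

For given $E$ and $P$ they hold at most a certain density $N_c(E,P)$, which is reached by the Planck distribution, $\alpha=0$. In particular

$$N_c(E,0)=\kappa_*E^{3/4},\qquad\kappa_*=\frac{8\pi\zeta(3)}{(24\pi\zeta(4))^{3/4}}.\tag{1.4}$$

A gas with $N>N_c$ is called overpopulated, or supercritical.

Blaizot, Gelis, Liao, McLerran and Venugopalan [BGLMV] observed that the gluons produced in a heavy ion collision are overpopulated. They argued that a condensate must form if elastic collisions dominate. Numerical studies indicate that the onset takes place in finite time (cf. [BLM], [MHZG]). The distributions of physical interest are far from isotropic (cf. [EGJMW]). We have not found a proof of this finite time singularity in the literature. The mathematical work that we know on the relativistic quantum equation concerns the equilibria and related models [EMV], and solutions near a regular equilibrium for massive particles [BJY].

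More is known for non-relativistic hard spheres. Escobedo and Velázquez obtained a local condition for blow-up in [EV1], and proved in [EV2] that every bounded, isotropic, homogeneous, supercritical solution blows up in finite time. Further results on condensation are in [Lu], [CL], [LuoL]. For anisotropic data, local solutions were constructed in [BE], and global ones for a class of small data in [LL].

We prove that overpopulation forces a singularity of (1.1) in finite time, with no symmetry assumption. The scheme comes from [EV2]. The entropy is bounded, so a global solution must have small dissipation at some times. At those times $f/(1+f)$ is close to an exponential, and the excess particles have to concentrate. In [EV2] concentration is turned into blow-up by the condition in [EV1]. That condition rests on a monotonicity formula for isotropic distributions, which is not available here.

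We replace it by an inequality showing that concentration itself dissipates entropy. If $D(f)$ is the dissipation, then for large $\lambda$

$$\int_{\{f>\lambda\}}f\,\frac{dp}{|p|}\le C\Big(\lambda^{-\nu}\int_{\{f\ge1/2\}}\frac{dp}{|p|}+D(f)^{1/2}\Big),\tag{1.5}$$

with absolute constants $C,\nu>0$. This inequality is Lorentz invariant, so it covers collimated beams as well as concentration at $p=0$.

The idea of its proof is as follows. In spinor variables, which range over $\mathbb C^2$, collisions become linear maps. Consider chains of five collisions with one highly occupied state. If they dissipate little, the set $\{f\ge\lambda/2.02\}$ contains most of the dilation of $\{f\ge\lambda\}$ by the factor $6/5$. Since $(6/5)^4>2.02$, the mass carried by the level sets decays geometrically. The spreading of level sets by collisions recalls the lower bounds of Carleman and of Pulvirenti and Wennberg [PW], although no time evolution is involved here.

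Our results have the following limits. We do not continue the solutions after the singularity, and so we do not prove that a Dirac mass forms. Local existence is proved only for constant $W$. The constant in the bound for the lifespan comes from a compactness argument. Number-changing processes, which can prevent condensation of gluons [BLMT], are not part of (1.1).

The paper is organized as follows. Section 2 introduces the spinor variables and the notions of solution, and Section 3 states the main results. Section 4 proves local well-posedness and the entropy inequality. Section 5 proves (1.5). Section 6 studies distributions with small dissipation. Section 7 concludes the proofs of the blow-up theorems, and Section 8 gives subcritical data that blow up.

## 2. Well-posedness results: Mild and dissipative solutions.

### 2.1 Spinor variables.

The following parametrization is standard in the theory of scattering amplitudes (see for instance [Z]). To $\xi\in\mathbb C^2$ we associate $p=p(\xi)$ by

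$$2\xi\xi^\dagger=\begin{pmatrix}|p|+p_3&p_1-ip_2\\p_1+ip_2&|p|-p_3\end{pmatrix},\qquad\text{so that }|p|=|\xi|^2.$$

Functions of $p$ are identified with functions of $\xi$ that are invariant under $\xi\mapsto e^{i\varphi}\xi$. We write $d\xi$ for $4/\pi$ times the Lebesgue measure. Then $dp/|p|$ corresponds to $d\xi$, and $dp$ to $|\xi|^2d\xi$.

Let $d\omega$ be the uniform probability on $S^3=\{\omega=(a,b)\in\mathbb C^2:|a|^2+|b|^2=1\}$. Under $d\omega$ the variables $|a|^2\in[0,1]$, $\arg a$ and $\arg b$ are independent and uniform. Given $\xi,\eta\in\mathbb C^2$, put

$$\xi'=a\xi+b\eta,\qquad\eta'=-\bar b\xi+\bar a\eta.\tag{2.1}$$

This map is unitary on $\mathbb C^4$, and $\xi=\bar a\xi'-b\eta'$. It preserves $\xi\xi^\dagger+\eta\eta^\dagger$, which is the total energy and momentum.

Lorentz transformations act on spinors through $SL(2,\mathbb C)$ and commute with (2.1). In the centre of momentum frame $\xi$ and $\eta$ are orthogonal and have equal length. There $\xi'$ is uniformly distributed on a sphere, so the direction of $p(\xi')$ is uniform on $S^2$. For constant $W$, equation (1.1) therefore becomes an equation of Kac type:

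$$|\xi|^2(\partial_t+\hat p\cdot\nabla_x)f=W\iint q(f)\,d\eta\,d\omega.\tag{2.2}$$

From now on $f,f_*,f',f'_*$ denote the values at $\xi,\eta,\xi',\eta'$, and we use the same convention for other functions. Let

$$X=ff_*(1+f')(1+f'_*),\qquad Y=f'f'_*(1+f)(1+f_*),$$

so that $q(f)=Y-X$. Exchanging the two incoming particles, or the incoming and outgoing pairs, gives the usual identity

$$\iiint q(f)\,\chi\,d\xi\, d\eta\, d\omega=\frac14\iiint(Y-X)(\chi+\chi_*-\chi'-\chi'_*)\,d\xi\, d\eta\, d\omega\tag{2.3}$$

for functions $\chi(p)$, whenever the gain and loss terms converge absolutely. The dissipation of entropy is

$$D(f)=\frac14\iiint\Gamma\,d\xi\, d\eta\, d\omega,\qquad\Gamma=(X-Y)\log\frac XY.\tag{2.4}$$

We set $\Gamma=0$ if $X=Y=0$, and $\Gamma=\infty$ if exactly one of them vanishes. With these conventions $\Gamma$ is nonnegative and lower semicontinuous in $(X,Y)$. Under (1.2) the entropy production of (1.1) is at least $W_0D(f)$.

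### 2.2 Mild solutions.

Let $\mathbb T^3=\mathbb R^3/(\ell\mathbb Z)^3$, with any $\ell>0$. Fix $\gamma>4$ and let $w=(1+|p|)^\gamma$. We write $\mathcal X=L^1(d\xi;C(\mathbb T^3))$ and

$$|f|_1=\int\sup_x|f|\,d\xi,\qquad\|f\|=\operatorname*{ess\,sup}_\xi\ \sup_x\,w|f|.$$

**Definition 2.1.** A function $f_0\ge0$ is *admissible* if $f_0\in\mathcal X$, $\|f_0\|<\infty$ and $\int\min_xf_0\,d\xi>0$. A *mild solution* on $[0,T)$ is a nonnegative $f\in C([0,T);\mathcal X)$, with $\|f(t)\|$ locally bounded, that satisfies (2.2) integrated along the lines $t\mapsto x+t\hat p$.

**Theorem 2.2.** *Let $W$ be constant and $f_0$ admissible. There is a unique mild solution with datum $f_0$, defined on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then*

$$\limsup_{t\to T_{\max}}\|f(t)\|=\infty.\tag{2.5}$$

*If $f_0$ does not depend on $x$, neither does $f$, and (2.5) holds with the unweighted $L^\infty$ norm.*

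### 2.3 Dissipative solutions.

The blow-up argument uses only the balance laws, so we state it for any function that satisfies them.

**Definition 2.3.** A measurable $f\ge0$ is a *dissipative solution* on $[0,T)$ with datum $f_0$ if the following holds. The density $N+E$ is locally integrable, on $[0,T)\times\mathbb R^3$ for $f$ and on $\mathbb R^3$ for $f_0$. For $\chi\in\{1,|p|,p_1,p_2,p_3\}$,

$$\partial_t\int\chi f\,dp+\nabla_x\cdot\int\hat p\,\chi f\,dp=0,\qquad\partial_tS(f)+\nabla_x\cdot\int\hat p\,s(f)\,dp\ge W_0D(f),\tag{2.6}$$

in the sense of distributions on $[0,T)\times\mathbb R^3$, with the initial values given by $f_0$.

**Proposition 2.4.** *Mild solutions are dissipative solutions, with $W_0=W$.*

## 3. Statements of the main results.

### 3.1 Subcritical and supercritical data.

For $\beta$ as in (1.3) let

$$J(\beta)=\int e^{-\beta_0|p|+\beta'\cdot p}\,dp=\frac{8\pi\beta_0}{(\beta_0^2-|\beta'|^2)^2},\qquad s_*=\frac{4\zeta(4)}{\zeta(3)}\approx3.60.$$

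For $|P|<E$ we define

$$N_c(E,P)=\frac1{s_*}\inf_\beta\big\{\beta_0E-\beta'\cdot P+\zeta(4)J(\beta)\big\}.\tag{3.1}$$

The next facts are classical. We include the proof in order to fix the constants.

**Proposition 3.1.**

1. *$S(M_{\alpha,\beta})\ge(s_*+\alpha)N(M_{\alpha,\beta})$.*
2. *Every $f\ge0$ satisfies $S(f)\le\beta_0E(f)-\beta'\cdot P(f)+\zeta(4)J(\beta)$ for all $\beta$.*
3. *$N_c(E,P)$ is the particle density of the Planck distribution with energy $E$ and momentum $P$, and (1.4) holds.*

**Proof.** Let $y=\beta_0|p|-\beta'\cdot p$ and $M=M_{\alpha,\beta}$. Then $s(M)=(\alpha+y)M+\log(1+M)$. Expanding in powers of $e^{-\alpha-y}$ gives

$$N(M)=J\sum_{k\ge1}\frac{e^{-k\alpha}}{k^3},\qquad S(M)=\alpha N(M)+4J\sum_{k\ge1}\frac{e^{-k\alpha}}{k^4}.$$

The quotient of the second sum by the first is the mean of $1/k$ for the weights $e^{-k\alpha}k^{-3}$. It increases with $\alpha$, and this proves 1.

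Statement 2 follows by integrating $s(f)\le yf-\log(1-e^{-y})$. Equality holds there for $f=M_{0,\beta}$.

The function in (3.1) is convex, and it tends to infinity at the boundary of the cone and at infinity. At its minimum point, $M_{0,\beta}$ has energy $E$ and momentum $P$. The minimum value is $S(M_{0,\beta})=s_*N(M_{0,\beta})$. When $P=0$ the minimum point is $\beta'=0$, $\beta_0^4=24\pi\zeta(4)/E$. ∎

For a periodic datum, let $\bar N,\bar E,\bar P$ be the averages over $\mathbb T^3$ of $N(f_0),E(f_0),P(f_0)$. We call $f_0$ *supercritical* if $\bar N>N_c(\bar E,\bar P)$, and *subcritical* if $\bar N<N_c(\bar E,\bar P)$.

### 3.2 Blow-up Theorem for supercritical data.

**Theorem 3.2.** *Given $\delta,K>0$, there is a constant $C(\delta,K)$ with the following property. Let $f$ be a periodic dissipative solution on $[0,T)$ whose datum satisfies*

$$\bar N\ge(1+\delta)N_c(\bar E,\bar P),\qquad0<\bar E\le K\bar N^{4/3}.$$

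*Then*

$$T\le\frac{C(\delta,K)}{W_0\,\bar N^{1/3}}.\tag{3.2}$$

Every supercritical datum satisfies these hypotheses for some $\delta$ and $K$. If $\bar P=0$ one can take $K=\kappa_*^{-4/3}$. Theorem 2.2 and Proposition 2.4 then give:

**Corollary 3.3.** *Let $W$ be constant. For every admissible supercritical datum, $T_{\max}$ is finite, obeys (3.2), and (2.5) holds. In the homogeneous case $\limsup_{t\to T_{\max}}\|f(t)\|_{L^\infty}=\infty$.*

The threshold is optimal. The equilibria with $\alpha>0$ are global mild solutions, and for them $N/N_c\to1$ as $\alpha\to0$.

### 3.3 A local blow-up condition.

No confinement is needed if the gas is overpopulated in a large enough region. Let $B(R)$ be the ball of radius $R$ centred at the origin.

**Theorem 3.4.** *Given $\delta>0$, there is a constant $C_\delta$ with the following property. For a datum $f_0$ on $\mathbb R^3\times\mathbb R^3$ and $R,T>0$, let*

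$$n=\frac1{|B(R+T)|}\int_{B(R)}N(f_0)\,dx,\qquad e=\frac1{|B(R+T)|}\int_{B(R+2T)}E(f_0)\,dx.$$

*If $n\ge(1+\delta)\kappa_*e^{3/4}$ and $W_0\,n^{1/3}\,T>C_\delta$, there is no dissipative solution on $[0,T)$ with datum $f_0$.*

## 4. Local well-posedness and dissipation of entropy.

Rescaling $t$ and $x$, we take $W=1$. The right-hand side of (2.2) is $\mathcal G(f)-f\mathcal L(f)$, where

$$\mathcal G(f)=\iint f'f'_*(1+f_*)\,d\eta\, d\omega,\qquad\mathcal L(f)=\iint\big[f_*(1+f'+f'_*)-f'f'_*\big]\,d\eta\, d\omega.$$

The difficulty is that the rate $\mathcal L(f)/|\xi|^2$ is unbounded and has no obvious sign. A cancellation makes it positive near $\xi=0$.

**Lemma 4.1.** *Let $u,v\in\mathcal X$ with $\|u\|,\|v\|\le K$, and let $0<\varepsilon<1$. At every $x$ and $\xi$,*

$$w\iint|u'v'_*|\,d\eta\, d\omega\le C\Big(\|u\|\int|v|\,d\xi+\|v\|\int|u|\,d\xi\Big),\tag{4.1}$$

$$w|\mathcal G(u)-\mathcal G(v)|+|\mathcal L(u)-\mathcal L(v)|\le C_K\|u-v\|,\tag{4.2}$$

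$$|\mathcal G(u)-\mathcal G(v)|+|\mathcal L(u)-\mathcal L(v)|\le C_K\big(\varepsilon^2\|u-v\|+\varepsilon^{-4}|u-v|_1\big).\tag{4.3}$$

*Moreover $\mathcal L(u)(x,\xi)\to\int u(x,\eta)\,d\eta$ as $\xi\to0$, uniformly in $x$.*

**Proof.** The maps $\eta\mapsto\xi'$ and $\eta\mapsto\eta'$ have Jacobians $|b|^4$ and $|a|^4$, and one of these is at least $1/4$. This gives (4.1) for $|\xi|\le1$.

Let $|\xi|>1$. Since $\xi=\bar a\xi'-b\eta'$, either $|a||\xi'|\ge|\xi|/2$ or $|b||\eta'|\ge|\xi|/2$. In the first case $|u(\xi')|\le C\|u\||a|^4/w(\xi)$, while $\int|v(\eta')|\,d\eta=|a|^{-4}\int|v|$. The second case is symmetric. This proves (4.1), and (4.2) follows from it.

For (4.3), write the differences as sums of products in which one factor is $u-v$. Where $\min(|a|,|b|)\ge\varepsilon$, integrate that factor in $\eta$ and bound the others in $L^\infty$. The remaining values of $\omega$ have measure at most $2\varepsilon^2$. For them the integral in $\eta$ is at most $C_K\|u-v\|$, because each product contains a factor at $\eta$, or factors at both $\xi'$ and $\eta'$.

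The same splitting, with the continuity of translations in $\mathcal X$, shows that $\mathcal L(u)$ is continuous at $\xi=0$, uniformly in $x$. At $\xi=0$ we have $p'=yp_*$ and $p'_*=(1-y)p_*$, with $y$ uniform in $[0,1]$. Fix the direction of $p_*$ and let $U(r)=u(r\hat p_*)$. In the variables $r_1=|p'|$, $r_2=|p'_*|$, the quadratic terms of $\mathcal L$ give

$$\int_0^\infty\!\!\int_0^\infty\big[U(r_1+r_2)\big(U(r_1)+U(r_2)\big)-U(r_1)U(r_2)\big]dr_1dr_2=\Big(\int U\Big)^2-\Big(\int U\Big)^2=0.$$

Only the linear term is left. ∎

**Proof of Proposition 2.4.** On compact time intervals $f\le C/w$. The conservation laws then follow from (2.3), since $\gamma>4$.

For the entropy we regularize in the manner of [DL]. Let $f_\varepsilon=f+\varepsilon/w$ with $\varepsilon<1/2$, and define $X_\varepsilon,Y_\varepsilon$ from $f_\varepsilon$. The chain rule along characteristics and (2.3) give

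$$\partial_tS(f_\varepsilon)+\nabla_x\cdot\int\hat p\,s(f_\varepsilon)\,dp=\frac14\iiint(X-Y)\log\frac{X_\varepsilon}{Y_\varepsilon}.$$

We have the bounds

$$|X_\varepsilon-X|\le\frac{C\varepsilon}{ww_*},\qquad|Y_\varepsilon-Y|\le\frac{C\varepsilon}{w'w'_*},\qquad\Big|\log\frac{X_\varepsilon}{Y_\varepsilon}\Big|\le C\log\frac{2+|\xi|^2+|\eta|^2}\varepsilon.$$

Hence the right-hand side equals $D(f_\varepsilon)+O(\varepsilon|\log\varepsilon|)$. Let $\varepsilon\to0$, using dominated convergence on the left and Fatou's lemma on the right. ∎

**Proof of Theorem 2.2.** Let $m_0=\int\min_xf_0\,d\xi$. By Lemma 4.1 there is $r\in(0,1)$ such that $\mathcal L(f_0)\ge3m_0/4$ for $|\xi|\le r$. Fix any

$$K\ge2^\gamma\Big(\|f_0\|+\frac{2(1+\sup\mathcal G(f_0))}{m_0}\Big).$$

Let $\mathcal K$ be the set of nonnegative $u\in C([0,T];\mathcal X)$ with $\|u(t)\|\le K$ and $|u(t)-f_0|_1\le\delta_0$. By (4.3), if $\delta_0$ is small, every $u\in\mathcal K$ satisfies

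$$\mathcal G(u)\le1+\sup\mathcal G(f_0),\qquad\mathcal L(u)\ge m_0/2\qquad\text{for }|\xi|\le r.\tag{4.4}$$

For $u\in\mathcal K$, let $v\ge0$ be the solution of

$$|\xi|^2(\partial_t+\hat p\cdot\nabla_x)v+\mathcal L(u)v=\mathcal G(u),\qquad v(0)=f_0.$$

For $|\xi|\le r$, (4.4) gives $wv\le K$. For $|\xi|>r$, (4.2) gives $wv\le e^{CT}(\|f_0\|+CT)\le K$ if $T$ is small. Consequently

$$\Big|\frac d{dt}v(t,x+t\hat p,\xi)\Big|\le\frac C{|\xi|^2w}\in L^1(d\xi).\tag{4.5}$$

Free transport is a strongly continuous group of isometries of $\mathcal X$. Therefore $v\in\mathcal K$ for small $T$.

Take $u_1,u_2\in\mathcal K$ with images $v_1,v_2$. Put $A=\sup_t\|u_1-u_2\|$ and $B=\sup_t|u_1-u_2|_1$. The difference $z=v_1-v_2$ solves the linear equation with coefficient $\mathcal L(u_1)$, zero datum and source

$$F=\mathcal G(u_1)-\mathcal G(u_2)-v_2\big(\mathcal L(u_1)-\mathcal L(u_2)\big).$$

Thus $|z|\le\min(2/m_0,T/|\xi|^2)\sup_{t,x}|F|$ for $|\xi|\le r$, and $|z|\le CT\sup_{t,x}|F|$ for $|\xi|>r$. By (4.2) and (4.3),

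$$\sup_t\|z\|\le C_1(\varepsilon^2A+\varepsilon^{-4}B+TA),\qquad\sup_t|z|_1\le C_1TA.$$

Choose $\varepsilon$ with $C_1\varepsilon^2\le1/4$. For small $T$, the map $u\mapsto v$ is a contraction of $\mathcal K$ for the complete distance $A+2C_1\varepsilon^{-4}B$. This proves local existence.

Any mild solution belongs to $\mathcal K$ if $K$ is large and $T$ is small, which gives local uniqueness. Admissibility is preserved, because $f(t,x+t\hat p,\xi)\ge e^{-Ct/|\xi|^2}f_0(x,\xi)$. So there is a unique maximal solution. If $\|f(t)\|$ stays bounded up to a finite $T_{\max}$, then by (4.5) $f(t)$ converges in $\mathcal X$ to an admissible function, and the solution can be extended. This proves (2.5).

Finally, let $f_0$ be independent of $x$. By uniqueness so is $f$. Suppose that $\|f(t)\|_{L^\infty}$ is bounded. Then $\int f\,d\xi\le C\|f\|_{L^\infty}+N$ is bounded as well. By (4.1), $w\,\partial_tf\le C\|f\|$ for $|\xi|\ge1$, and Gronwall's lemma bounds $\|f(t)\|$ on finite intervals. ∎

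## 5. An upper estimate for the mass in the region where $f$ is large.

In this section $f:\mathbb C^2\to[0,\infty)$ is measurable, $|\cdot|$ denotes measure with respect to $d\xi$ or $d\xi\,d\omega$, and all constants are absolute.

**Proposition 5.1.** *There are $C,\nu>0$ such that (1.5) holds for every $\lambda\ge2000$.*

We use the function $h=\log(1+1/f)\in(0,\infty]$. It satisfies

$$f\le\frac1h,\qquad1+f\ge\max\Big(1,\frac1h\Big),\qquad f\ge\frac1{2h}\ \text{ if }h\le1.\tag{5.1}$$

Throughout the section $\varepsilon=10^{-3}$. The first lemma gives the cost of two kinds of unbalanced collision.

**Lemma 5.2.** *Suppose that $f_*>0$.*

1. *If $h\le1$ and $h'\ge(1+\varepsilon)(h+h_*)$, then $\Gamma\ge cf_*/h$.*
2. *If $h',h'_*\le1$ and $h\ge(1+\varepsilon)(h'+h'_*)$, then $\Gamma\ge cf_*/\max(h',h'_*)$.*

**Proof.** If one of the four values of $h$ is infinite, then $\Gamma=\infty$ in both cases. Otherwise let $\Delta=\log(X/Y)=h'+h'_*-h-h_*$. Then

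$$\Gamma=\max(X,Y)\,|\Delta|\,(1-e^{-|\Delta|})\ge c\max(X,Y)\min(|\Delta|,\Delta^2).$$

In the first case put $H=\max(h',h'_*)$. Then $\Delta\ge\varepsilon H/(1+\varepsilon)$, and $X\ge ff_*\max(1,H^{-2})$ by (5.1). Hence $\Gamma\ge cff_*\ge cf_*/h$.

In the second case $-\Delta\ge\varepsilon h/(1+\varepsilon)$ and $Y\ge f_*f'f'_*\max(1,1/h)$. Hence

$$\Gamma\ge cf_*f'f'_*\,h\ge cf_*\frac{h'+h'_*}{h'h'_*},$$

which implies the claim. ∎

Now fix the partner $\eta$. For $\omega=(a,b)$ write

$$T_\omega\xi=a\xi+b\eta,\qquad\omega^\perp=(-\bar b,\bar a).$$

The outgoing spinors in (2.1) are $T_\omega\xi$ and $T_{\omega^\perp}\xi$. The next lemma says that both products of a collision of $\frac65\xi$ with $\eta$ can also be reached from $\xi$, each by two collisions with $\eta$.

**Lemma 5.3.** *Let $\rho=6/5$. There are random variables $\omega_j=(a_j,b_j)\in S^3$, $0\le j\le4$, each with a bounded density with respect to $d\omega$ and with $|a_j|\ge1/2$, such that for all $\xi$ and $\eta$*

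$$T_{\omega_0}(\rho\xi)=T_{\omega_2}T_{\omega_1}\xi,\qquad T_{\omega_0^\perp}(\rho\xi)=T_{\omega_4}T_{\omega_3}\xi.\tag{5.2}$$

**Proof.** The first identity means

$$a_2a_1=\rho a_0,\qquad a_2b_1+b_2=b_0.\tag{5.3}$$

Write $\omega_j=(\sqrt{y_j}\,e^{i\varphi_j},\sqrt{1-y_j}\,e^{i\psi_j})$. Choose the following variables independently:

- $y_0$ uniform in a small interval centred at $1/2$;
- $y_1$ uniform in a small interval centred at $\rho/\sqrt2=0.848\ldots$;
- $\varphi_0,\psi_0,\varphi_1$ uniform on the circle.

Set $y_2=\rho^2y_0/y_1$ and $\varphi_2=\varphi_0-\varphi_1$. This gives the first equation in (5.3), and $y_2$ is close to $\rho/\sqrt2$.

At the centres of the two intervals, the lengths

$$\ell_1=\sqrt{y_2(1-y_1)},\qquad\ell_2=\sqrt{1-y_2},\qquad\ell_0=\sqrt{1-y_0}$$

are $0.358\ldots$, $0.389\ldots$ and $0.707\ldots$. They satisfy the strict triangle inequalities, and this persists if the intervals are small. So there are angles $\vartheta_1,\vartheta_2$, depending continuously on $(y_0,y_1)$, with $\ell_1e^{i\vartheta_1}+\ell_2e^{i\vartheta_2}=\ell_0$. The choice

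$$\psi_1=\psi_0+\vartheta_1-\varphi_2,\qquad\psi_2=\psi_0+\vartheta_2$$

gives the second equation in (5.3).

Given $(y_0,y_1)$, each pair $(\varphi_j,\psi_j)$ is uniform on the torus. Each $y_j$ has a bounded density. Hence $\omega_0,\omega_1,\omega_2$ have bounded densities. Since $\omega_0^\perp$ has the same law as $\omega_0$, the same construction applied to $\omega_0^\perp$ produces $\omega_3$ and $\omega_4$. ∎

**Proof of Proposition 5.1.** Let $\mathcal U_\tau=\{h\le\tau\}$ and $V(\tau)=|\mathcal U_\tau|$. Since $\mathcal U_1\subset\{f\ge1/2\}$, we may assume that $V(1)$ and $D(f)$ are finite. For $f(\eta)>0$ put

$$d(\eta)=\frac1{f(\eta)}\iint\Gamma\,d\xi\,d\omega,\qquad\text{so that}\qquad\int f(\eta)\,d(\eta)\,d\eta\le4D(f).$$

In Steps 1 to 3, $\eta$ is fixed with $d(\eta)<\infty$ and $\tau_1:=h(\eta)/\varepsilon<1$.

*Step 1: exceptional collisions.* Let $\kappa=(1+\varepsilon)^2$. For $\tau_1\le\tau\le1$ define

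$$\mathcal A_\tau=\{(\xi,\omega):\ h(\xi)\le\tau,\ \ h(T_\omega\xi)>\kappa\tau\},$$

$$\mathcal B_\tau=\{(\xi,\omega):\ h(T_\omega\xi)\le\tau,\ \ h(T_{\omega^\perp}\xi)\le\tau,\ \ h(\xi)>2(1+\varepsilon)\tau\}.$$

On $\mathcal A_\tau$ we have $h+h_*\le(1+\varepsilon)\tau$, so the first part of Lemma 5.2 applies. On $\mathcal B_\tau$ the second part applies.

A given $(\xi,\omega)$ can lie in $\mathcal A_\tau$ only for $\tau\ge h$, and in $\mathcal B_\tau$ only for $\tau\ge\max(h',h'_*)$. Integrating first in $\tau$, we obtain

$$\int_{\tau_1}^1\big(|\mathcal A_\tau|+|\mathcal B_\tau|\big)\frac{d\tau}{\tau^2}\le C\,d(\eta).\tag{5.4}$$

*Step 2: growth of the level sets.* Let $\Lambda=2.02$, so that $2(1+\varepsilon)\kappa^2<\Lambda$. Let $\tau_1\le\tau\le1/\Lambda$ and $\xi\in\mathcal U_\tau$. Suppose that none of the following five events occurs:

$$(\xi,\omega_1)\in\mathcal A_\tau,\qquad(T_{\omega_1}\xi,\omega_2)\in\mathcal A_{\kappa\tau},$$

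$$(\xi,\omega_3)\in\mathcal A_\tau,\qquad(T_{\omega_3}\xi,\omega_4)\in\mathcal A_{\kappa\tau},\qquad(\rho\xi,\omega_0)\in\mathcal B_{\kappa^2\tau}.$$

The failure of the first four implies that $h\le\kappa^2\tau$ at both points in (5.2). The failure of the fifth then gives $h(\rho\xi)\le\Lambda\tau$.

For fixed values of the $\omega_j$, the maps $T_{\omega_1}$, $T_{\omega_3}$ and $\xi\mapsto\rho\xi$ are affine, with Jacobian at least $1/16$. So the set of $\xi$ for which one of the events occurs has measure at most $16$ times that of a section of the corresponding exceptional set, taken at a single $\omega_j$. Taking expectations and using the bounded densities, we get

$$V(\tau)\le\rho^{-4}V(\Lambda\tau)+C\big(|\mathcal A_\tau|+|\mathcal A_{\kappa\tau}|+|\mathcal B_{\kappa^2\tau}|\big).\tag{5.5}$$

*Step 3: iteration.* Let $I(\tau)=\int_{\tau_1}^\tau V(y)\,y^{-2}dy$ for $\tau\ge\tau_1$, and $I(\tau)=0$ otherwise. By (5.4) and (5.5),

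$$I(\tau)\le\theta I(\Lambda\tau)+C\,d(\eta)\quad\text{for }\tau\le1/\Lambda,\qquad\theta=\frac\Lambda{\rho^4}=\frac{2.02}{2.0736}<1.$$

The number $I(1)$ is finite, and $I(1)\le I(1/\Lambda)+\Lambda V(1)$. Hence $I(1)\le C(V(1)+d(\eta))$. Iterating, with $\nu$ defined by $\Lambda^{-\nu}=\theta$, we find

$$I(\tau)\le C\big(\tau^\nu V(1)+d(\eta)\big),\qquad0<\tau\le1.\tag{5.6}$$

*Step 4: integration in $\eta$.* Let $\tau=1/\lambda\le\varepsilon/2$ and $\eta\in\mathcal U_\tau$. For $\xi\in\mathcal U_\tau$ we have $\max(h(\xi),\tau_1)\le\tau/\varepsilon$. By Fubini's theorem and (5.1),

$$I(2\tau/\varepsilon)\ge\int_{\mathcal U_\tau}\frac{d\xi}{2\max(h(\xi),\tau_1)}\ge\frac\varepsilon2\int_{\mathcal U_\tau}\min(f(\xi),f(\eta))\,d\xi.$$

Let $F_k=\{\lambda<f\le k\}\subset\mathcal U_\tau$ and $m_k=\int_{F_k}f\,d\xi<\infty$. Combine the last inequality with (5.6), multiply by $f(\eta)$ and integrate over $F_k$. Keeping only the pairs with $f(\xi)\le f(\eta)$ and using symmetry, we obtain

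$$\frac{m_k^2}2\le\iint_{F_k\times F_k}f(\eta)\min(f(\xi),f(\eta))\,d\xi\, d\eta\le C\big(\lambda^{-\nu}V(1)\,m_k+D(f)\big).$$

Therefore $m_k\le C(\lambda^{-\nu}V(1)+D(f)^{1/2})$. Letting $k\to\infty$ gives (1.5). ∎

## 6. Distributions with small dissipation of entropy.

As in [EV2], we first identify the limit of $Q=f/(1+f)$. Proposition 5.1 then shows that no particles are lost in the limit.

**Proposition 6.1.** *Let $f_n=f_n(p)\ge0$ satisfy $N(f_n)=1$, $E(f_n)\le K$ and $D(f_n)\to0$. Then a subsequence converges, almost everywhere and in $L^1(dp)$, to one of the distributions (1.3).*

**Proof.** *Step 1: compactness.* Let $Q_n=f_n/(1+f_n)\in[0,1]$. We have $|\log x-\log y|\ge|x-y|$ on $(0,1]$, and $\Gamma$ contains the factor $(1+f)(1+f_*)(1+f')(1+f'_*)\ge1$. Hence

$$\iiint\big(Q_n(\xi)Q_n(\eta)-Q_n(\xi')Q_n(\eta')\big)^2d\xi\, d\eta\, d\omega\le4D(f_n).\tag{6.1}$$

Put $g_n=Q_ne^{-|\xi|^2}$. Since $|\xi|^2+|\eta|^2$ is conserved by (2.1), inequality (6.1) and the Cauchy–Schwarz inequality give

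$$\Big\|g_n\int g_n\,d\eta-G_n\Big\|_{L^2}\to0,\qquad G_n(\xi):=\iint g_n(\xi')g_n(\eta')\,d\eta\, d\omega.\tag{6.2}$$

We claim that $G_n$ is bounded in $H^1(\mathbb C^2)$. This is an elementary case of the smoothing property of gain terms (cf. [Li], [BD]). Take Fourier transforms on $\mathbb C^2=\mathbb R^4$. Using $\xi=\bar a\xi'-b\eta'$ and the phase invariance of $g_n$, we have

$$\hat G_n(k)=2\int_0^{1/2}\hat g_n(\sqrt y\,k)\,\hat g_n(\sqrt{1-y}\,k)\,dy.$$

Up to a constant factor, the restriction of $\hat g_n$ to a complex line is the two-dimensional Fourier transform of the marginal of $g_n$ on that line. These marginals are uniformly bounded in $L^2$, because $0\le g_n\le e^{-|\xi|^2}$. By Plancherel's theorem,

$$\int_0^1|\hat g_n(\sqrt y\,k)|^2dy=\frac1\pi\int_{\{z\in\mathbb C:\,|z|<1\}}|\hat g_n(zk)|^2dz\le\frac C{|k|^2}.$$

Consequently $|k|^2|\hat G_n(k)|^2\le C\int_{1/2}^1|\hat g_n(\sqrt y\,k)|^2dy$. Integration in $k$ proves the claim.

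Along a subsequence, either $\int g_n\to0$ or $\int g_n$ is bounded below. In the second case (6.2) and Rellich's theorem make $g_n$ compact in $L^2_{\rm loc}$. In both cases a further subsequence of $Q_n$ converges almost everywhere to some $Q$.

*Step 2: the limit.* By (6.1) and Fatou's lemma, $QQ_*=Q'Q'_*$ almost everywhere. Also $0\le Q\le1$, and $Q\in L^1(d\xi)$ because $\int Q_n\,d\xi\le C+N(f_n)$.

Suppose that $Q\not\equiv0$. Let $\chi$ be the characteristic function of the probability density proportional to $Qe^{-|\xi|^2}$. Integrating the identity in $\eta$ gives $\chi(k)=\chi(ak)\chi(\bar bk)$ for almost every $\omega$, and by continuity for all $\omega$. In particular

$$\chi(k)=\chi(k/\sqrt2)^2=\chi(2^{-j/2}k)^{2^j}\qquad\text{for all }j\ge1.$$

The density is even and has finite second moments. Letting $j\to\infty$ shows that it is Gaussian. By phase invariance, $Q=\exp(-\alpha-\xi^\dagger A\xi)$ with $A$ Hermitian. Integrability gives $A>0$, and $Q\le1$ gives $\alpha\ge0$. A positive Hermitian form equals $\beta_0|p|-\beta'\cdot p$ with $\beta_0>|\beta'|$.

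Thus $f_n\to M$ almost everywhere, where $M=Q/(1-Q)$ is either zero or of the form (1.3).

*Step 3: no loss of particles.* The sets $\{f_n\ge1/2\}$ have $d\xi$-measure at most $C+2N(f_n)$. By Proposition 5.1, for $R>0$ and $\lambda\ge2000$,

$$1=N(f_n)\le\int_{|p|\le R}\min(f_n,\lambda)\,dp+CR\big(\lambda^{-\nu}+D(f_n)^{1/2}\big)+\frac KR.$$

Let $n\to\infty$, then $\lambda\to\infty$, then $R\to\infty$. This gives $N(M)\ge1$, and Fatou's lemma gives $N(M)\le1$. So $M\ne0$, and the convergence holds in $L^1(dp)$ by Scheffé's lemma. ∎

**Proposition 6.2.** *Given $\delta,K>0$, there is $c>0$ such that every $f=f(p)\ge0$ with*

$$0<N<\infty,\qquad E\le KN^{4/3},\qquad(1+\delta)S\le s_*N$$

*satisfies $D(f)\ge cN^{4/3}$.*

**Proof.** Replacing $f(p)$ by $f(p/\lambda)$ multiplies $N$ and $S$ by $\lambda^3$, and $E$ and $D$ by $\lambda^4$. We may therefore assume $N=1$.

If the statement fails, there is a sequence as in Proposition 6.1 with $S(f_n)\le s_*/(1+\delta)$. Its limit $M$ is a Bose–Einstein distribution with $N(M)=1$. Since $s\ge0$, Fatou's lemma gives $S(M)\le s_*/(1+\delta)$. This contradicts the first part of Proposition 3.1. ∎

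## 7. End of the Proof of Theorems 3.2 and 3.4.

We first pass from one point $x$ to averages. Let $\langle\cdot\rangle$ denote the average in $x$ over a set of finite positive measure.

**Lemma 7.1.** *Given $\delta,K>0$, there is $c>0$ such that every $f(x,p)\ge0$ with*

$$0<\langle N\rangle<\infty,\qquad\langle E\rangle\le K\langle N\rangle^{4/3},\qquad(1+\delta)\langle S\rangle\le s_*\langle N\rangle$$

*satisfies $\langle D\rangle\ge c\langle N\rangle^{4/3}$.*

**Proof.** Let $\delta'=\delta/(2+2\delta)$ and $K'=K(2/\delta')^{4/3}$. Consider the sets

$$Z_1=\{x:(1+\delta/2)S>s_*N\},\qquad Z_2=\{x:E>K'N^{4/3}\}.$$

The hypothesis on the entropy gives $\langle N\mathbf 1_{Z_1}\rangle\le(1-\delta')\langle N\rangle$. Hölder's inequality gives

$$\langle N\mathbf 1_{Z_2}\rangle\le\big(\langle E\rangle/K'\big)^{3/4}\le\frac{\delta'}2\langle N\rangle.$$

So the complement $Z$ of $Z_1\cup Z_2$ satisfies $\langle N\mathbf 1_Z\rangle\ge\delta'\langle N\rangle/2$. On $Z$, Proposition 6.2 applies with the constants $\delta/2$ and $K'$. By Jensen's inequality,

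$$\langle D\rangle\ge c\langle N^{4/3}\mathbf 1_Z\rangle\ge c\big(\delta'\langle N\rangle/2\big)^{4/3}.\qquad∎$$

**End of the Proof of Theorem 3.2.** We average over $\mathbb T^3$. By (2.6), for almost every $t$ the averages of $N,E,P$ equal $\bar N,\bar E,\bar P$, and

$$W_0\int_0^t\langle D\rangle\,dt'\le\langle S(t)\rangle.$$

Average the second part of Proposition 3.1 and take the infimum in $\beta$. This gives

$$\langle S(t)\rangle\le s_*N_c(\bar E,\bar P)\le\frac{s_*\bar N}{1+\delta}.$$

By Lemma 7.1, $\langle D\rangle\ge c\bar N^{4/3}$ for almost every $t$. Hence $cW_0\bar N^{4/3}t\le s_*\bar N$ for almost every $t<T$, which is (3.2). ∎

**Remark 7.2.** Conservation of particles was used only to keep the gas overpopulated. Suppose that a periodic $f$ satisfies (2.6) except for the law with $\chi=1$. The same proof shows that the times at which $\langle N(t)\rangle\ge(1+\delta)N_c(\bar E,\bar P)$ form a set of finite measure. Any global continuation of this kind must therefore lose the excess particles, as the formation of a condensate would require.

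**End of the Proof of Theorem 3.4.** Suppose that a dissipative solution exists on $[0,T)$. Let $\psi$ be smooth and nonincreasing. Since $|\hat p|=1$,

$$(\partial_t+\hat p\cdot\nabla_x)\psi(|x|-t)\ge0,\qquad(\partial_t+\hat p\cdot\nabla_x)\psi(|x|+t)\le0.$$

We use such functions in (2.6), and let $\psi$ tend to the indicator of a half-line. Writing $B_t=B(R+t)$, we obtain for almost every $t<T$

$$\int_{B_t}N(t)\ge n|B_T|,\qquad\int_{B_t}E(t)\le e|B_T|,\qquad W_0\int_0^t\!\!\int_{B_{t'}}D\,dx\,dt'\le\int_{B_t}S(t).\tag{7.1}$$

Let $\vartheta=|B_t|/|B_T|\le1$, and take averages over $B_t$. Then $\langle N\rangle\ge n/\vartheta$ and $\langle E\rangle\le e/\vartheta$. Proposition 3.1 with $\beta'=0$ gives

$$\langle S\rangle\le s_*\kappa_*\langle E\rangle^{3/4}\le\frac{s_*\kappa_*e^{3/4}}\vartheta\le\frac{s_*n}{(1+\delta)\vartheta}\le\frac{s_*\langle N\rangle}{1+\delta}.$$

Thus Lemma 7.1 applies with $K=\kappa_*^{-4/3}$, and

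$$\int_{B_t}D\,dx\ge c|B_t|(n/\vartheta)^{4/3}\ge c|B_T|\,n^{4/3},\qquad\int_{B_t}S\,dx\le s_*n|B_T|.$$

The last inequality in (7.1) now gives $cW_0n^{1/3}T\le s_*$. The theorem follows with $C_\delta=s_*/c$. ∎

## 8. Blow-up for subcritical data.

The condition in Theorem 3.4 ignores the data outside a ball. Supercriticality is therefore sufficient for blow-up but not necessary.

**Theorem 8.1.** *Let $W$ be constant. On every sufficiently large torus there are admissible subcritical data for which $T_{\max}<\infty$.*

**Proof.** Let $F(p)\ge0$ be radial, continuous and compactly supported, with $N(F)\ge(1+2\delta)\kappa_*E(F)^{3/4}$ for some $\delta>0$. A large multiple of any nonzero function of this kind has that property. Let $M$ be a distribution (1.3) with $\alpha>0$ and $\beta'=0$. By Proposition 3.1, $N(M)<\kappa_*E(M)^{3/4}$.

Fix $T$ with $WN(F)^{1/3}T>2C_\delta$. Let $\chi(x)\in[0,1]$ be continuous, equal to $1$ on $B(R+2T)$ and supported in $B(R+2T+1)$. Extend it periodically with a large period $\ell$, and put

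$$f_0=\chi F+(1-\chi)M.$$

This datum is admissible. As $R\to\infty$, the numbers $n$ and $e$ in Theorem 3.4 tend to $N(F)$ and $E(F)$. We fix $R$ so large that the hypotheses of that theorem hold. By Proposition 2.4, $T_{\max}<T$.

On the other hand $\bar P=0$, and $(\bar N,\bar E)\to(N(M),E(M))$ as $\ell\to\infty$. So $f_0$ is subcritical for large $\ell$. ∎
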